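\documentclass[11pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\mbf}[1]{\mathbf{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\newenvironment{cpf}{\begin{trivlist}\item[]{\em Proof of Claim.}}{\hspace*{\fill}$\diamond$\end{trivlist}}

\title{On integer programs with a $\Delta$-modular augmented matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Shevchenko conjectured that integer programs can be solved in polynomial time when the minors of the constraint matrix $\mbf{A}$ are bounded by a constant $\Delta$.
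The conjecture is open for every $\Delta\ge 3$.
We prove, for every $\Delta$, the variant in which the bound is placed on the augmented matrix $[\mbf{A}\ \mbf{b}]$: one can then find an integer solution, or decide that none exists, in polynomial time.
If the bound also covers the objective row, then one can find an optimal solution.
More generally, one can optimize in polynomial time over a homogeneous $\Delta$-modular system when a fixed number of its variables carry arbitrary linear constraints and an arbitrary linear objective.
In particular, the conjecture holds when the right-hand side and the objective have a bounded number of nonzero entries, of any size.
The algorithm is deterministic and makes no assumption on the structure of $\mbf{A}$.
It rests on a greedy rounding procedure that can only fail by exhibiting a facet on which the determinant bound is halved.
\end{abstract}

\section{Introduction}\label{secIntro}

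The integer programming problem asks for an integer solution of a system of linear constraints, written either as $\mbf{A}\mbf{x}\le\mbf{b}$ or as $\mbf{A}\mbf{x}=\mbf{b}$, $\mbf{x}\ge\mbf{0}$.
Although the problem is $\mathcal{NP}$-hard, it becomes tractable when certain parameters of the data are fixed.
Lenstra~\cite{Len83} gives a polynomial algorithm for a fixed number of variables, and Papadimitriou~\cite{Pap81} gives a pseudopolynomial algorithm for a fixed number of equations.
The size of the minors is a parameter that restricts neither the number of variables nor the number of constraints.

Let $\Delta$ be a positive integer.
We call an integer matrix $\mbf{A}$ {\bf $\Delta$-modular} if its minors of order $\rank(\mbf{A})$ lie in $[-\Delta,\Delta]$, and {\bf totally $\Delta$-modular} if its minors of every order do.
Shevchenko~\cite{She97} conjectured that, for fixed $\Delta$, integer programs with a totally $\Delta$-modular constraint matrix can be solved in polynomial time.
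This is classical for $\Delta=1$.
For $\Delta=2$, feasibility is settled by Veselov and Chirkov~\cite{VC09} and optimization by Artmann, Weismantel, and Zenklusen~\cite{AWZ17}.
Every case $\Delta\ge3$ is open; see~\cite{FGH26} for a recent account.

The known results for larger $\Delta$ impose further structure on $\mbf{A}$.
Fiorini, Joret, Weltge, and Yuditsky~\cite{FJWY} treat matrices with two nonzero entries per row.
Aprile et al.~\cite{AFJ} treat matrices that become the transpose of a network matrix after a few rows and columns are deleted.
N\"agele, N\"obel, Santiago, and Zenklusen~\cite{NSZ22,NNSZ} give randomized feasibility algorithms when $\Delta\le4$ and all maximal minors lie in $\{0,\pm\Delta\}$.
The conjecture has also prompted a study of $\Delta$-modular matrices in general.
For example, Paat, Stallknecht, Walsh, and Xu~\cite{PSWX} bound their number of columns and identify configurations that they cannot contain.

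The conjecture has two recognized variants, in which the bound on the minors is imposed after $\mbf{A}$ is augmented by the right-hand side or by the objective; see~\cite{GMPV,She97}.
The variant with the objective has been verified for some graph problems~\cite{AZ11,GM16}.
We study the variant with the right-hand side, which as far as we know has been open for every $\Delta\ge3$.

\begin{problem}\label{probAug}
For fixed $\Delta$, can the integer programming problem be solved in polynomial time when the minors of $[\mbf{A}\ \mbf{b}]$ are bounded by $\Delta$ in absolute value?
\end{problem}

Our first main result answers Problem~\ref{probAug} positively.
We state it with separate bounds for $\mbf{A}$ and $[\mbf{A}\ \mbf{b}]$.
Throughout, logarithms have base $2$, and $\langle\text{input}\rangle$ is the encoding length of the input.

\begin{theorem}\label{thmMain}
Let $\Delta\le\beta$ be positive integers.
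Let $\mbf{A}\in\Z^{r\times n}$ be $\Delta$-modular, and let $\mbf{b}\in\Z^r$ be such that $[\mbf{A}\ \mbf{b}]$ is $\beta$-modular.
In time
\[
(n+1)^{O(\beta\Delta^2\log^2(2\Delta))}\cdot\langle\mathrm{input}\rangle^{O(1)}
\]
one can find $\mbf{x}\in\Z^n_{\ge0}$ with $\mbf{A}\mbf{x}=\mbf{b}$, or decide that there is none.
If $\{\mbf{x}\in\R^n_{\ge0}:\mbf{A}\mbf{x}=\mbf{b}\}$ is bounded, then the first factor can be replaced by $(n+1)^{\beta\log\Delta}$.
\end{theorem}

Our second main result allows an objective, and right-hand sides of any size, as long as they enter through a fixed number of columns.
To {\bf solve} an optimization problem means to return an optimal solution or to report correctly that the problem is infeasible or unbounded.

\begin{theorem}\label{thmParam}
Fix positive integers $\Delta$ and $k$.
There is a polynomial time algorithm that solves
\[
\max\left\{\mbf{c}^\top\mbf{y}:\ \mbf{A}\mbf{x}=\mbf{H}\mbf{y},\ \ \mbf{Q}\mbf{y}\le\mbf{q},\ \ \mbf{x}\in\Z^n_{\ge0},\ \ \mbf{y}\in\Z^k\right\}
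\]
whenever $[\mbf{A}\ \mbf{H}]\in\Z^{r\times(n+k)}$ is $\Delta$-modular.
The rational data $\mbf{c}$, $\mbf{Q}$, and $\mbf{q}$ are arbitrary.
\end{theorem}

Every system $\mbf{A}\mbf{x}=\mbf{b}$ has this form with $k=1$, so it is the bound on the minors that makes the problem tractable.
For systems of inequalities we obtain the following.

\begin{corollary}\label{corIneq}
Fix positive integers $\Delta$ and $k$, and let $\mbf{A}\in\Z^{m\times n}$, $\mbf{b}\in\Z^m$, and $\mbf{c}\in\Z^n$.
The problem $\max\{\mbf{c}^\top\mbf{x}:\mbf{A}\mbf{x}\le\mbf{b},\ \mbf{x}\in\Z^n\}$ can be solved in polynomial time in each of the following cases.
\begin{enumerate}[label=$(\arabic*)$,leftmargin=*]
\item\label{cor1} The matrix $\left[\begin{smallmatrix}\mbf{A}&\mbf{b}\\ \mbf{c}^\top&0\end{smallmatrix}\right]$ is totally $\Delta$-modular.
This includes the feasibility problem when $[\mbf{A}\ \mbf{b}]$ is totally $\Delta$-modular.
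\item\label{cor2} The matrix $\mbf{A}$ is totally $\Delta$-modular, and each of $\mbf{b}$ and $\mbf{c}$ has at most $k$ nonzero entries.
\item\label{cor3} The matrix $\mbf{A}$ is $\Delta$-modular and its rows generate $\Z^n$, the vector $\mbf{b}$ has at most $k$ nonzero entries, and $\mbf{c}=\mbf{0}$.
\end{enumerate}
\end{corollary}

These results hold for every $\Delta$, in every dimension, and without restrictions on the pattern of nonzero entries of $\mbf{A}$.
They do not prove Shevchenko's conjecture itself, which allows arbitrary $\mbf{b}$ and $\mbf{c}$.
In Section~\ref{secFuture} we say which step of the proof needs the hypothesis on $\mbf{b}$.

The proof uses neither Seymour's decomposition of regular matroids nor graph minors.
We subtract columns of $\mbf{A}$ from $\mbf{b}$ for as long as the remainder stays in $\cone(\mbf{A})$.
If every column has lattice height $0$ or $1$ over every facet of a pointed cone, then the remainder reaches $\mbf{0}$; this is the familiar behavior of compressed polytopes~\cite{OH01,Sul06}.
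Otherwise the procedure may get stuck, and then it yields a facet over which some column has height at least $2$.
The columns inside that facet have minors at most $\Delta/2$, measured in the lattice of the facet.
A solution uses few columns outside the facet because $\mbf{b}$ has bounded height.
We therefore enumerate those columns and recurse, to depth at most $\log\Delta$.
The depth is bounded for the same reason that stacks are bounded in~\cite[\S2]{PSWX}: determinants multiply along a block-triangular form.

For Theorem~\ref{thmParam} we also show that the attainable vectors $\mbf{y}$ form a monoid whose generators are bounded in terms of $\Delta$ and $k$ alone.
This step builds on a theorem of Kuhlmann and Weismantel~\cite{KW}.
It is related to a result of Veselov~\cite{Ves08}, who shows that a solvable system as in Theorem~\ref{thmMain} has a solution with small entries; that result does not give an algorithm.

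Section~\ref{secIndex} collects facts about determinants.
Section~\ref{secBounded} gives the algorithm for systems whose linear relaxation is bounded.
Section~\ref{secProofs} proves the results stated above, and Section~\ref{secFuture} lists open problems.

\medskip
\noindent{\bf Notation and definitions.}
Vectors and matrices are written in bold, and $[n]:=\{1,\dotsc,n\}$.
The columns of $\mbf{A}\in\Z^{r\times n}$ are $\mbf{a}_1,\dotsc,\mbf{a}_n$.
For $I\subseteq[n]$, we write $\mbf{A}_I$ for the matrix of columns indexed by $I$, $V_I$ for their real span, and $\mbf{x}_I$ for the corresponding part of a vector $\mbf{x}$.
The cone generated by the columns of a matrix $\mbf{M}$ is $\cone(\mbf{M})$.
Sets of columns are always understood as indexed families.

Let $V\subseteq\R^r$ be a rational subspace.
A linear form $\varphi$ on $V$ is {\bf primitive} if $\varphi(V\cap\Z^r)=\Z$.
If $F\subseteq\Z^r$ is a basis of $V$, then its {\bf index} $\iota(F)$ is the index in $V\cap\Z^r$ of the lattice generated by $F$; we set $\iota(\varnothing)=1$.
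Equivalently, $\iota(F)=|\det_V F|$, where $\det_V$ is the determinant in coordinates given by a basis of the lattice $V\cap\Z^r$.
It also equals the greatest common divisor of the maximal minors of $F$.
For an integer matrix $\mbf{M}$, we let $\delta(\mbf{M})$ be the largest index of a linearly independent set of its columns.
This quantity does not increase when columns are deleted.

We use the standard polynomial algorithms for linear programming and the Hermite normal form; see~\cite{Sch86}.

\section{Indices of Sets of Columns}\label{secIndex}

The following lemma is the lattice form of the rule that volume equals base times height.

\begin{lemma}\label{lemHeight}
Let $\varphi$ be a primitive form on a rational subspace $V\subseteq\R^r$, and let $F\subseteq\Z^r$ be a basis of $\ker\varphi$.
If $\mbf{v}\in V\cap\Z^r$ and $\varphi(\mbf{v})\ne0$, then $\iota(F\cup\{\mbf{v}\})=|\varphi(\mbf{v})|\cdot\iota(F)$.
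\end{lemma}

\begin{proof}
A basis of the lattice $\ker\varphi\cap\Z^r$, together with a vector $\mbf{u}\in V\cap\Z^r$ satisfying $\varphi(\mbf{u})=1$, is a basis of $V\cap\Z^r$.
In this basis, the matrix of $F\cup\{\mbf{v}\}$ is block triangular.
Its diagonal blocks have determinants $\pm\iota(F)$ and $\varphi(\mbf{v})$.
\end{proof}

\begin{lemma}\label{lemBasic}
Let $\mbf{M}$ be an integer matrix with column space $V$.
\begin{enumerate}[label=$(\arabic*)$,leftmargin=*]
\item\label{b1} The value $\delta(\mbf{M})$ is attained by a basis of $V$. If $\mbf{M}$ is $\Delta$-modular, then $\delta(\mbf{M})\le\Delta$.
\item\label{b2} If $\varphi$ is a primitive form on $V$ whose kernel is spanned by columns of $\mbf{M}$, then $|\varphi(\mbf{v})|\le\delta(\mbf{M})$ for every column $\mbf{v}$.
\item\label{b3} If a column of $\mbf{M}$ is a linear combination of linearly independent columns, then the coefficients have absolute value at most $\delta(\mbf{M})$.
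Every nonzero vector of minimal support in $\ker\mbf{M}$ is a positive multiple of an integer vector $\mbf{g}$ with $\|\mbf{g}\|_\infty\le\delta(\mbf{M})$.
\item\label{b4} If $\mbf{z}$ is an integer vector, then $\delta([\mbf{M}\ \ \mbf{M}\mbf{z}])\le\max\{1,\|\mbf{z}\|_1\}\cdot\delta(\mbf{M})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lemHeight}, enlarging a linearly independent set does not decrease its index.
The index of a basis of $V$ formed by columns divides a nonzero minor of order $\rank(\mbf{M})$.
This proves~\ref{b1}.
Statement~\ref{b2} is immediate from Lemma~\ref{lemHeight}.

For~\ref{b3}, let $\mbf{v}=\sum_{\mbf{f}\in F}x_{\mbf{f}}\,\mbf{f}$ with $F$ linearly independent.
By Cramer's rule, $|x_{\mbf{f}}|=\iota((F\setminus\{\mbf{f}\})\cup\{\mbf{v}\})/\iota(F)$ whenever $x_{\mbf{f}}\ne0$.
This bounds the coefficients.
Multiplying the relation by $\iota(F)$ gives an integer dependency whose nonzero entries are indices up to sign.
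Every dependency of minimal support is a multiple of one obtained in this way.

For~\ref{b4}, it suffices by~\ref{b1} to bound the index of a basis $F\cup\{\mbf{M}\mbf{z}\}$ of $V$, where $F$ consists of columns of $\mbf{M}$.
Since $\det_V$ is linear in its last argument, this index is at most $\|\mbf{z}\|_1\,\delta(\mbf{M})$.
\end{proof}

The next result is due to Kuhlmann and Weismantel~\cite{KW}, up to the value of the threshold.
It is needed only for Theorem~\ref{thmParam}.
We include a proof, which follows their idea, to keep the paper self-contained.

\begin{proposition}[Kuhlmann and Weismantel~\cite{KW}]\label{propUnit}
Let $\mbf{A}\in\Z^{r\times n}$ satisfy $\delta(\mbf{A})\le\Delta$ and $n-\rank(\mbf{A})\ge\Delta^2$.
Then $\ker\mbf{A}$ contains a nonzero vector with entries in $\{-1,0,1\}$.
\end{proposition}

\begin{proof}
Let $\mbf{A}_B$ be a basis of the column space whose index is $d:=\delta(\mbf{A})$.
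Write $\mbf{a}_i=\mbf{A}_B\mbf{u}_i$ for $i\notin B$, and let $\mbf{U}$ be the matrix with columns $\mbf{u}_i$.
A nonzero minor of $\mbf{U}$ equals, up to sign, the index of another basis divided by $d$.
Hence every minor of $\mbf{U}$ has absolute value at most $1$.

The group $(V_B\cap\Z^r)/\mbf{A}_B\Z^B$ has order $d$, and there are at least $d^2$ columns outside $B$.
Thus $d$ of them, say $\mbf{a}_1,\dotsc,\mbf{a}_d$, lie in one class.
The differences $\mbf{u}_i-\mbf{u}_j$ for $i,j\in[d]$ and the sum $\mbf{u}_1+\dots+\mbf{u}_d$ are then integer vectors.
It suffices to show that the sum, or a difference with $i\ne j$, has all entries in $\{-1,0,1\}$.

Suppose that no such difference does.
For all distinct $i,j\in[d]$, some row $\rho_{ij}$ of $\mbf{U}$ then has entries $\pm(1,-1)$ in columns $i$ and $j$.
The entry of $\rho_{ij}$ in any other column $\ell\in[d]$ is an integer.
If it were nonzero, then it would agree with the entry in column $i$ or the entry in column $j$, say the former.
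The rows $\rho_{ij}$ and $\rho_{i\ell}$ would then give a minor $\pm2$ in columns $i$ and $\ell$.
So, on the first $d$ columns, $\rho_{ij}$ has only its two given nonzero entries.

Let $\rho$ be any row of $\mbf{U}$.
On the first $d$ columns, the rows $\rho_{12},\rho_{23},\dotsc,\rho_{d-1,d},\rho$ have determinant equal, up to sign, to the sum of the entries of $\rho$.
This determinant is zero or a minor of $\mbf{U}$.
Therefore $\|\mbf{u}_1+\dots+\mbf{u}_d\|_\infty\le1$.
\end{proof}

\section{The Bounded Case}\label{secBounded}

In this section we solve systems whose linear relaxation is a polytope.
We allow some variables to be free, since such variables appear when we reduce the general case to this one.

Fix $\mbf{A}\in\Z^{r\times n}$ and disjoint sets $N,B\subseteq[n]$, and put $E:=N\cup B$.
The variables in $N$ are nonnegative, and those in $B$ are free.
We assume that the pair $(N,B)$ is {\bf bounded}, meaning that
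\begin{equation}\label{eqBounded}
\mbf{x}\in\R^E,\quad \mbf{A}_E\mbf{x}=\mbf{0},\quad \mbf{x}_N\ge\mbf{0}\qquad\Longrightarrow\qquad\mbf{x}=\mbf{0}.
\end{equation}
For $I\subseteq E$ and $\mbf{v}\in\Z^r$, define
\[
P(I,\mbf{v}):=\left\{\mbf{x}\in\R^I:\ \mbf{A}_I\mbf{x}=\mbf{v},\ \ \mbf{x}_{N\cap I}\ge\mbf{0}\right\}.
\]
By~\eqref{eqBounded}, each of these sets is a polytope.

A {\bf high facet} for $I$ is a pair $(\varphi,j)$, where $\varphi$ is a primitive form on $V_I$ and $j\in I$, such that
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item\label{h1} $\varphi(\mbf{a}_i)\ge0$ for all $i\in I$, and $\varphi(\mbf{a}_i)=0$ for all $i\in(B\cap I)\setminus\{j\}$;
\item\label{h2} the columns $\mbf{a}_i$ with $i\in I$ and $\varphi(\mbf{a}_i)=0$ span $\ker\varphi$; and
\item\label{h3} $\varphi(\mbf{a}_j)\ge2$.
\end{enumerate}

\subsection{Greedy Rounding}

The first proposition needs no bound on any minor.

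\begin{proposition}\label{propRound}
Let $I\subseteq E$ and $\mbf{v}\in\Z^r$ satisfy $P(I,\mbf{v})\ne\varnothing$.
In polynomial time one can find an integer point of $P(I,\mbf{v})$ or a high facet for $I$.
\end{proposition}

\begin{proof}
We will use the following form of separation.
Let $K$ be a cone that spans $V_I$ and is generated by finitely many integer vectors, and let $\mbf{u}\in V_I\setminus K$ be rational.
The forms on $V_I$ that are nonnegative on $K$ and take the value $-1$ at $\mbf{u}$ make up a nonempty polyhedron without lines.
A vertex of this polyhedron can be computed in polynomial time, and it vanishes on $\dim V_I-1$ linearly independent generators of $K$.
After scaling by a positive number, we obtain a primitive form $\varphi$ that is nonnegative on $K$, is negative at $\mbf{u}$, and has its kernel spanned by generators of $K$.
We say that $\varphi$ {\bf separates} $\mbf{u}$ from $K$.

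Set $K_0:=\cone(\mbf{A}_{N\cap I})+V_{B\cap I}$, so that $P(I,\mbf{v}')\ne\varnothing$ if and only if $\mbf{v}'\in K_0$.
Start with $\mbf{v}':=\mbf{v}$.
For each $i\in N\cap I$ in turn, compute
\[
t_i:=\left\lfloor\max\{x_i:\ \mbf{x}\in P(I,\mbf{v}')\}\right\rfloor
\]
and replace $\mbf{v}'$ by $\mbf{v}'-t_i\mbf{a}_i$.
Thus $t_i$ is the largest number of copies of $\mbf{a}_i$ that can be subtracted without leaving $K_0$.
It is at most the maximum of $x_i$ over $P(I,\mbf{v})$, so all numbers have polynomial size.

Let $\mbf{w}$ be the final value of $\mbf{v}'$.
Then $\mbf{w}\in K_0\cap\Z^r$ and
\begin{equation}\label{eqStuck}
\mbf{w}-\mbf{a}_i\notin K_0\qquad\text{for all }i\in N\cap I.
\end{equation}
Indeed, if $\mbf{w}-\mbf{a}_i\in K_0$, then adding back the columns subtracted after step $i$ shows that $t_i$ was not the largest possible.
Compute a point $\mbf{z}\in P(I,\mbf{w})$.
There are three cases.

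Suppose first that $z_j>0$ for some $j\in N\cap I$.
By~\eqref{eqStuck}, we can find a form $\varphi$ that separates $\mbf{w}-\mbf{a}_j$ from $K_0$.
It vanishes on $V_{B\cap I}$, so~\ref{h1} and~\ref{h2} hold.
Moreover,
\[
\varphi(\mbf{a}_j)>\varphi(\mbf{w})\ge z_j\,\varphi(\mbf{a}_j)\ge0.
\]
It follows that $\varphi(\mbf{a}_j)>0$, and hence that $\varphi(\mbf{w})>0$.
Both numbers are integers, so $\varphi(\mbf{a}_j)\ge2$.
Thus $(\varphi,j)$ is a high facet.

Suppose next that $\mbf{z}_{N\cap I}=\mbf{0}$ and $z_j\notin\Z$ for some $j\in B\cap I$.
Set
\[
K_1:=\cone(\mbf{A}_{(N\cap I)\cup\{j\}})+V_{(B\cap I)\setminus\{j\}}.
\]
By~\eqref{eqBounded}, we have $-\mbf{a}_j\notin K_1$.
Let $\varphi$ separate $-\mbf{a}_j$ from $K_1$.
Again~\ref{h1} and~\ref{h2} hold, and $\varphi(\mbf{a}_j)$ is a positive integer.
The number $\varphi(\mbf{w})=z_j\,\varphi(\mbf{a}_j)$ is an integer while $z_j$ is not, so $\varphi(\mbf{a}_j)\ge2$.
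Thus $(\varphi,j)$ is a high facet.

In the remaining case $\mbf{z}_{N\cap I}=\mbf{0}$ and $\mbf{z}_{B\cap I}$ is an integer vector.
Then $x_i:=t_i$ for $i\in N\cap I$ and $x_i:=z_i$ for $i\in B\cap I$ defines an integer point of $P(I,\mbf{v})$.
\end{proof}

A high facet does not certify infeasibility.
For $2x_1+3x_2=7$, the procedure subtracts the first column three times and is stuck at $\mbf{w}=1$, although $(2,1)$ is a solution.
The facet tells us instead which variables to enumerate.

\subsection{Branching on High Facets}

\begin{proposition}\label{propBranch}
Let $(N,B)$ be bounded, let $\mbf{b}\in\Z^r$, and suppose that $\delta(\mbf{A}_E)\le\Delta$ and $\delta([\mbf{A}_E\ \mbf{b}])\le\beta$.
One can find an integer point of $P(E,\mbf{b})$, or decide that there is none, in time
\[
(n+1)^{O(\beta\Delta\log^2(2\Delta))}\cdot\langle\mathrm{input}\rangle^{O(1)}.
\]
If $B=\varnothing$, then the first factor can be replaced by $(n+1)^{\beta\log\Delta}$.
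\end{proposition}

\begin{proof}
Write $P:=P(E,\mbf{b})$.
We may assume that $P\ne\varnothing$, so $\mbf{b}\in V_E$.
If $\mbf{x}$ is a vertex of $P$, then the columns indexed by $B\cup\supp(\mbf{x})$ are linearly independent.
Since $P$ is a polytope, Lemma~\ref{lemBasic}\ref{b3} gives
\begin{equation}\label{eqBox}
\|\mbf{x}\|_\infty\le\beta\qquad\text{for all }\mbf{x}\in P.
\end{equation}
Set $T:=\beta$ if $B=\varnothing$, and $T:=\lfloor\beta(1+\Delta\log\Delta)\rfloor$ otherwise.

The algorithm explores a tree.
A node is a pair $(I,\boldsymbol{\xi})$, where $I\subseteq E$ and $\boldsymbol{\xi}\in\Z^{E\setminus I}$ is nonnegative on $N\setminus I$.
It represents the points $\mbf{x}\in P$ with $\mbf{x}_{E\setminus I}=\boldsymbol{\xi}$.
The root has $I=E$.
At a node $(I,\boldsymbol{\xi})$, put $\mbf{v}:=\mbf{b}-\mbf{A}_{E\setminus I}\,\boldsymbol{\xi}$ and proceed as follows.
\begin{enumerate}[label=\arabic*.,leftmargin=*]
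\item If $P(I,\mbf{v})=\varnothing$, then the node is a leaf.
\item Otherwise apply Proposition~\ref{propRound}.
If it returns an integer point, then combine that point with $\boldsymbol{\xi}$, output the result, and stop.
\item If it returns a high facet $(\varphi,j)$, then set
\[
D:=\{i\in I:\ \varphi(\mbf{a}_i)>0\}\qquad\text{and}\qquad I':=I\setminus D.
\]
By~\ref{h1}, we have $D\cap B\subseteq\{j\}$.
Create a child $(I',\boldsymbol{\xi}')$ for every extension $\boldsymbol{\xi}'$ of $\boldsymbol{\xi}$ to an integer vector on $E\setminus I'$ that satisfies
\begin{equation}\label{eqChildren}
\boldsymbol{\xi}'_{D\cap N}\ge\mbf{0},\qquad\sum_{i\in D\cap N}\xi'_i\le T,\qquad\text{and}\qquad|\xi'_j|\le\beta\ \text{ if }j\in B.
\end{equation}
\end{enumerate}
If the whole tree is explored without an output, then the algorithm reports that $P$ has no integer point.
Any output is an integer point of $P$.
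We must bound the size of the tree and show that~\eqref{eqChildren} loses no solution.

\begin{claim}\label{claimDepth}
In Step~3 we have $\delta(\mbf{A}_{I'})\le\delta(\mbf{A}_I)/2$.
Consequently the tree has depth at most $\log\Delta$, and $|B\setminus I'|\le\log\Delta$.
\end{claim}

\begin{cpf}
By~\ref{h2}, we have $V_{I'}=\ker\varphi$.
Let $F$ be a basis of $V_{I'}$ that consists of columns of $\mbf{A}_{I'}$ and has index $\delta(\mbf{A}_{I'})$.
Lemma~\ref{lemHeight} and~\ref{h3} give
\[
\delta(\mbf{A}_I)\ge\iota(F\cup\{\mbf{a}_j\})=\varphi(\mbf{a}_j)\,\iota(F)\ge2\,\delta(\mbf{A}_{I'}).
\]
The bound on the depth follows because $\delta$ is always at least $1$.
Each step from a node to a child fixes at most one variable of $B$.
\end{cpf}

The form $\varphi$ is defined only on $V_I$, and $\mbf{v}$ changes from node to node.
The next two claims compare $\varphi$ with a facet of the original cone, where we can use the hypothesis on $\mbf{b}$.

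\begin{claim}\label{claimFace}
For every set $I$ arising in the algorithm, there is a linear form $\psi$ on $V_E$ with $\psi(\mbf{a}_i)=0$ for $i\in I$ and $\psi(\mbf{a}_i)>0$ for $i\in E\setminus I$.
\end{claim}

\begin{cpf}
For $I=E$, take $\psi=0$.
Suppose that $\psi$ works for $I$, and let $I'$ be obtained in Step~3.
Extend $\varphi$ linearly to $V_E$ in any way.
For small $\varepsilon>0$, the form $\psi+\varepsilon\varphi$ is positive on the columns indexed by $E\setminus I$.
It is also positive on those indexed by $D$, and it vanishes on those indexed by $I'$.
\end{cpf}

\begin{claim}\label{claimLoad}
In Step~3, every $\mbf{x}\in P$ satisfies $\sum_{i\in D\cap N}x_i\le\beta(1+\Delta|B\setminus I'|)$.
\end{claim}

\begin{cpf}
Let $\psi'$ be the form given by Claim~\ref{claimFace} for $I'$.
It is nonnegative on $C:=\cone(\mbf{A}_E)$, and $C$ spans $V_E$.
Hence $\psi'$ is a combination, with positive coefficients, of primitive forms that are nonnegative on $C$ and define facets of $C$.
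Each of these forms vanishes on the columns indexed by $I'$, because $\psi'$ does.
Since $\psi'(\mbf{a}_j)>0$, one of them, say $\theta$, satisfies $\theta(\mbf{a}_j)>0$.

The restriction of $\theta$ to $V_I$ vanishes on $V_{I'}=\ker\varphi$ and is positive at $\mbf{a}_j$.
It is therefore a positive multiple of $\varphi$.
As $\theta$ takes integer values on the columns, it follows that $\theta(\mbf{a}_i)\ge1$ for all $i\in D$.

The kernel of $\theta$ is spanned by columns of $\mbf{A}_E$.
Applying Lemma~\ref{lemBasic}\ref{b2} to $\mbf{A}_E$ and to $[\mbf{A}_E\ \mbf{b}]$, we get $0\le\theta(\mbf{a}_i)\le\Delta$ for all $i\in E$, and $\theta(\mbf{b})\le\beta$.
Together with~\eqref{eqBox}, this gives
\[
\sum_{i\in D\cap N}x_i\ \le\ \sum_{i\in N}\theta(\mbf{a}_i)\,x_i\ =\ \theta(\mbf{b})-\sum_{i\in B\setminus I'}\theta(\mbf{a}_i)\,x_i\ \le\ \beta+\beta\Delta|B\setminus I'|
\]
for every $\mbf{x}\in P$.
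\end{cpf}

Let $\mbf{x}$ be an integer point of $P$ represented by a node at which Step~3 is performed.
By~\eqref{eqBox} and Claims~\ref{claimDepth} and~\ref{claimLoad}, the vector $\mbf{x}_{E\setminus I'}$ satisfies~\eqref{eqChildren}.
So $\mbf{x}$ is represented by a child.
A node that represents $\mbf{x}$ is not discarded in Step~1, and the depth is finite.
Hence the algorithm outputs an integer point whenever $P$ has one.

There are at most $(n+1)^T$ nonnegative integer vectors on $D\cap N$ with sum at most $T$.
Thus a node has at most $(2\beta+1)(n+1)^T$ children, and at most $(n+1)^\beta$ children if $B=\varnothing$.
The depth is at most $\log\Delta$, and each node is processed in polynomial time.
The stated running times follow.
\end{proof}

When $B=\varnothing$, the proof uses only that $\theta(\mbf{b})\le\beta$ for the primitive forms $\theta$ defining facets of $\cone(\mbf{A}_E)$.
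In that case one may take $\beta$ to be the largest lattice distance from $\mbf{b}$ to a facet, whatever the other minors involving $\mbf{b}$ may be.

\section{The Proofs of Theorems~\ref{thmMain} and~\ref{thmParam}}\label{secProofs}

We first remove the assumption that the relaxation is bounded.
By Lemma~\ref{lemBasic}\ref{b1}, the following statement implies Theorem~\ref{thmMain}.

\begin{theorem}\label{thmGeneral}
The conclusions of Theorem~\ref{thmMain} hold for all $\mbf{A}\in\Z^{r\times n}$ and $\mbf{b}\in\Z^r$ with $\delta(\mbf{A})\le\Delta$ and $\delta([\mbf{A}\ \mbf{b}])\le\beta$.
\end{theorem}

\begin{proof}
We may assume that the linear relaxation is nonempty.
By linear programming, compute an integer vector $\mbf{w}\ge\mbf{0}$ with $\mbf{A}\mbf{w}=\mbf{0}$ whose support $Z$ contains the support of every nonnegative vector in $\ker\mbf{A}$.
Choose $B\subseteq Z$ such that $\mbf{A}_B$ is a basis of $V_Z$, and set $N:=[n]\setminus Z$ and $E:=N\cup B$.

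The pair $(N,B)$ is bounded.
To see this, let $\mbf{A}_E\mbf{x}=\mbf{0}$ with $\mbf{x}_N\ge\mbf{0}$, and extend $\mbf{x}$ by zeros to $\R^n$.
For large $\lambda$, the vector $\mbf{x}+\lambda\mbf{w}$ is nonnegative and lies in $\ker\mbf{A}$.
Hence $\mbf{x}_N=\mbf{0}$, and then $\mbf{x}_B=\mbf{0}$ by linear independence.

If the relaxation is bounded, then $Z=\varnothing$, and Proposition~\ref{propBranch} gives the result.
In general we use the following reduction.

\begin{claim}\label{claimFree}
The system $\mbf{A}\mbf{x}=\mbf{b}$ has a solution in $\Z^n_{\ge0}$ if and only if $P(E,\mbf{b}-\mbf{A}_Z\mbf{u})$ has an integer point for some $\mbf{u}\in\Z^Z_{\ge0}$ with $\|\mbf{u}\|_1\le\Delta-1$.
\end{claim}

\begin{cpf}
Suppose that $\mbf{x}'$ is such an integer point.
Extend $\mbf{x}'$ and $\mbf{u}$ by zeros to $\Z^n$.
Then $\mbf{x}'+\mbf{u}+\lambda\mbf{w}$ is a nonnegative integer solution for $\lambda=\|\mbf{x}'\|_\infty$.

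Conversely, let $\mbf{x}$ be a nonnegative integer solution.
The group $G:=(V_B\cap\Z^r)/\mbf{A}_B\Z^B$ has order at most $\Delta$.
Among the vectors $\mbf{u}\in\Z^Z_{\ge0}$ for which $\mbf{A}_Z\mbf{u}$ and $\mbf{A}_Z\mbf{x}_Z$ have the same class in $G$, choose one with $\|\mbf{u}\|_1$ minimum.
Write $\mbf{A}_Z\mbf{u}$ as a sum of $\|\mbf{u}\|_1$ columns.
Its partial sums, including the empty one, have distinct classes, since otherwise we could remove a block of consecutive terms.
Hence $\|\mbf{u}\|_1\le\Delta-1$.
We have $\mbf{A}_Z\mbf{x}_Z-\mbf{A}_Z\mbf{u}=\mbf{A}_B\mbf{z}$ for some $\mbf{z}\in\Z^B$, and $(\mbf{x}_N,\mbf{z})$ is the required point.
\end{cpf}

There are at most $(n+1)^{\Delta-1}$ choices for $\mbf{u}$.
For each of them, Lemma~\ref{lemBasic}\ref{b4} applied to $[\mbf{A}\ \mbf{b}]$ gives $\delta([\mbf{A}_E\ \ \mbf{b}-\mbf{A}_Z\mbf{u}])\le\Delta\beta$.
We apply Proposition~\ref{propBranch} to each choice, with $\Delta\beta$ in place of $\beta$.
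The proof of Claim~\ref{claimFree} turns any point that we find into a solution.
\end{proof}

We now turn to Theorem~\ref{thmParam}.
Given $[\mbf{A}\ \mbf{H}]\in\Z^{r\times(n+k)}$, define
\[
\mathcal{S}:=\left\{\mbf{y}\in\Z^k:\ \mbf{A}\mbf{x}=\mbf{H}\mbf{y}\text{ for some }\mbf{x}\in\Z^n_{\ge0}\right\}.
\]
This set contains $\mbf{0}$ and is closed under addition.
The point of the next proposition is that its bound does not depend on $r$ or $n$.

\begin{proposition}\label{propGen}
If $\delta([\mbf{A}\ \mbf{H}])\le\Delta$, then every element of $\mathcal{S}$ is a nonnegative integer combination of elements $\mbf{y}'\in\mathcal{S}$ with $\|\mbf{y}'\|_\infty\le\Delta(\Delta^2+k)$.
\end{proposition}

\begin{proof}
Let $\mbf{y}\in\mathcal{S}$.
Choose $\mbf{x}\in\Z^n_{\ge0}$ with $\mbf{A}\mbf{x}=\mbf{H}\mbf{y}$ whose support $I$ is minimal.

We first show that $\dim\ker\mbf{A}_I<\Delta^2$.
Otherwise Proposition~\ref{propUnit} gives a nonzero $\mbf{g}\in\{-1,0,1\}^I$ with $\mbf{A}_I\mbf{g}=\mbf{0}$.
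After changing its sign if necessary, $\mbf{g}$ has an entry $-1$.
For $\lambda:=\min\{x_i:g_i=-1\}$, the vector $\mbf{x}_I+\lambda\mbf{g}$ is then a nonnegative integer solution with smaller support, a contradiction.

Choose signs $\sigma_\ell\in\{-1,1\}$ with $\sigma_\ell y_\ell\ge0$ for $\ell\in[k]$, and consider the pointed cone
\[
C:=\left\{(\mbf{x}',\mbf{y}')\in\R^I\times\R^k:\ \mbf{A}_I\mbf{x}'=\mbf{H}\mbf{y}',\ \ \mbf{x}'\ge\mbf{0},\ \ \sigma_\ell y'_\ell\ge0\text{ for }\ell\in[k]\right\}.
\]
Its dimension is less than $\Delta^2+k$.
Its extreme rays consist of vectors of minimal support in the kernel of $[\mbf{A}_I\ \ {-\mbf{H}}]$.
By Lemma~\ref{lemBasic}\ref{b3}, each ray contains a nonzero integer vector with entries of absolute value at most $\Delta$.
Carath\'eodory's theorem gives such vectors $\mbf{g}_1,\dotsc,\mbf{g}_s$, with $s<\Delta^2+k$, and numbers $\lambda_1,\dotsc,\lambda_s\ge0$ for which
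\[
(\mbf{x}_I,\mbf{y})=\sum_{i=1}^s\lambda_i\mbf{g}_i=\sum_{i=1}^s\lfloor\lambda_i\rfloor\,\mbf{g}_i+\mbf{g}_0,
\qquad\text{where}\quad\mbf{g}_0:=\sum_{i=1}^s(\lambda_i-\lfloor\lambda_i\rfloor)\,\mbf{g}_i.
\]
The vectors $\mbf{g}_0,\dotsc,\mbf{g}_s$ are integer points of $C$ with entries of absolute value at most $\Delta(\Delta^2+k)$.
Their last $k$ coordinates give the required elements of $\mathcal{S}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmParam}]
By Lemma~\ref{lemBasic}\ref{b1}, we have $\delta([\mbf{A}\ \mbf{H}])\le\Delta$.
Set $R:=\Delta(\Delta^2+k)$.
For each $\mbf{y}\in\Z^k$ with $\|\mbf{y}\|_\infty\le R$, Lemma~\ref{lemBasic}\ref{b4} gives $\delta([\mbf{A}\ \ \mbf{H}\mbf{y}])\le kR\Delta$.
By Theorem~\ref{thmGeneral}, we can decide in polynomial time whether $\mbf{y}\in\mathcal{S}$, and find a corresponding $\mbf{x}$ if so.

Let $\mbf{y}_1,\dotsc,\mbf{y}_p$ be the elements of $\mathcal{S}$ found in this way, with corresponding solutions $\mbf{x}_1,\dotsc,\mbf{x}_p$.
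By Proposition~\ref{propGen}, the set $\mathcal{S}$ consists exactly of the nonnegative integer combinations of $\mbf{y}_1,\dotsc,\mbf{y}_p$.
Our problem is therefore equivalent to
\[
\max\left\{\sum_{i=1}^p\mu_i\,\mbf{c}^\top\mbf{y}_i:\ \sum_{i=1}^p\mu_i\,\mbf{Q}\mbf{y}_i\le\mbf{q},\ \ \boldsymbol{\mu}\in\Z^p_{\ge0}\right\}.
\]
This program has $p\le(2R+1)^k$ variables, which is a constant, so Lenstra's algorithm~\cite{Len83} solves it in polynomial time.
An optimal $\boldsymbol{\mu}$ yields the optimal solution $\mbf{x}=\sum_i\mu_i\mbf{x}_i$, $\mbf{y}=\sum_i\mu_i\mbf{y}_i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corIneq}]
If $\mbf{M}$ is totally $\Delta$-modular, then $[\mbf{M}\ \mbf{I}]$ is $\Delta$-modular.
It remains so when columns are negated or repeated.

For~\ref{cor1}, write $\mbf{x}=\mbf{x}^+-\mbf{x}^-$ and introduce slack variables $\mbf{s}$.
The problem is to maximize $y_2$ subject to $y_1=1$ and
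\[
\mbf{A}\mbf{x}^+-\mbf{A}\mbf{x}^-+\mbf{s}=y_1\mbf{b},\qquad\mbf{c}^\top\mbf{x}^+-\mbf{c}^\top\mbf{x}^-=y_2,
\]
where $\mbf{x}^+$, $\mbf{x}^-$, and $\mbf{s}$ are nonnegative integer vectors.
The matrix of these equations is $\Delta$-modular by the observation above.
Theorem~\ref{thmParam} applies with $k=2$.

For~\ref{cor2}, let $J:=\supp(\mbf{c})$, and let $\mbf{e}_1,\dotsc,\mbf{e}_m$ be the standard unit vectors.
Split only the variables outside $J$, and write the constraints as
\[
\mbf{A}_{[n]\setminus J}(\mbf{x}^+-\mbf{x}^-)+\mbf{s}=\sum_{\ell\in\supp(\mbf{b})}y_\ell\,\mbf{e}_\ell-\mbf{A}_J\mbf{x}_J,\qquad y_\ell=b_\ell\ \text{ for }\ell\in\supp(\mbf{b}).
\]
The objective and the last group of constraints involve only the at most $2k$ variables on the right of the first equation.
Theorem~\ref{thmParam} applies again.

For~\ref{cor3}, the hypothesis on the rows allows us to compute a unimodular matrix $\mbf{U}\in\Z^{m\times m}$ whose first $n$ columns form $\mbf{A}$.
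Let $\widehat{\mbf{A}}$ consist of the last $m-n$ rows of $\mbf{U}^{-1}$.
Then $\{\mbf{z}\in\Z^m:\widehat{\mbf{A}}\mbf{z}=\mbf{0}\}=\mbf{A}\Z^n$.
By Jacobi's theorem on complementary minors, $\widehat{\mbf{A}}$ and $\mbf{A}$ have the same maximal minors up to sign.
The map $\mbf{x}\mapsto\mbf{s}=\mbf{b}-\mbf{A}\mbf{x}$ is a bijection from the integer solutions of $\mbf{A}\mbf{x}\le\mbf{b}$ to the nonnegative integer solutions of $\widehat{\mbf{A}}\mbf{s}=\widehat{\mbf{A}}\mbf{b}$.
The vector $\widehat{\mbf{A}}\mbf{b}$ is an integer combination of at most $k$ columns of $\widehat{\mbf{A}}$.
We take these columns as $\mbf{H}$ in Theorem~\ref{thmParam} and fix $\mbf{y}$ to be the vector of coefficients.
\end{proof}

\section{Future Work}\label{secFuture}

The main open problem is still to remove the hypothesis on $\mbf{b}$.
Proposition~\ref{propRound} and Claim~\ref{claimDepth} hold for every right-hand side.
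So for any $\mbf{b}$ there is a branching tree of depth at most $\log\Delta$ whose leaves are decided by linear programming and greedy rounding.
The hypothesis on $\mbf{b}$ is used only to bound the number of children of a node, through~\eqref{eqBox} and Claim~\ref{claimLoad}.
A positive answer to the following question would give a polynomial feasibility algorithm for $\mbf{A}\mbf{x}=\mbf{b}$, $\mbf{x}\ge\mbf{0}$ whenever $\mbf{A}$ is $\Delta$-modular and $\Delta$ is fixed.

\begin{problem}
For fixed $\Delta$ and arbitrary $\mbf{b}$, can one compute in polynomial time a list of assignments to the set $D$ in Step~3 that includes the restriction of an integer solution whenever the node represents one?
\end{problem}

A second question concerns the objective.

\begin{problem}\label{probObj}
For fixed $\Delta$, can an arbitrary linear objective be optimized in polynomial time when $[\mbf{A}\ \mbf{b}]$ is totally $\Delta$-modular?
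\end{problem}

Problem~\ref{probObj} contains a difficult theorem.
Let $\mbf{A}$ be the edge--vertex incidence matrix of a graph with at most $t$ vertex-disjoint odd cycles, so that $\mbf{A}$ is totally $2^t$-modular.
Each nonsingular square subsystem of $\mbf{A}\mbf{x}=\mbf{1}$ has its solution in $\{0,\tfrac12,1\}$, and it follows that $[\mbf{A}\ \mbf{1}]$ is totally $2^t$-modular as well.
A positive answer would therefore include the algorithm of Fiorini et al.~\cite{FJWY} for maximum weight stable sets in these graphs.

Finally, the exponent in Theorem~\ref{thmMain} grows with $\Delta$ and $\beta$, and we do not know whether this is necessary.
We also do not know whether the assumption that the rows generate $\Z^n$ can be dropped from Corollary~\ref{corIneq}\ref{cor3}.
Without it, the equivalent system of equations acquires congruence constraints like those in~\cite{NSZ22,NNSZ}.

\begin{thebibliography}{99}

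\bibitem{AZ11}
V.~E. Alekseev and D.~V. Zakharova.
Independent sets in the graphs with bounded minors of the extended incidence matrix.
{\em Journal of Applied and Industrial Mathematics}, 5:14--18, 2011.

\bibitem{AFJ}
M.~Aprile, S.~Fiorini, G.~Joret, S.~Kober, M.~T. Seweryn, S.~Weltge, and Y.~Yuditsky.
Integer programs with nearly totally unimodular matrices: the cographic case.
In {\em Proceedings of SODA}, 2025. arXiv:2407.09477.

\bibitem{AWZ17}
S.~Artmann, R.~Weismantel, and R.~Zenklusen.
A strongly polynomial algorithm for bimodular integer linear programming.
In {\em Proceedings of STOC}, pages 1206--1219, 2017.

\bibitem{FGH26}
S.~Fiorini, J.~P. Gollin, T.~Huynh, S.~Keil, O.~Kwon, S.~Oum, R.~Sharma, and S.~Weltge.
Combinatorial optimization with bounded subdeterminants.
arXiv:2611.13065, 2026.

\bibitem{FJWY}
S.~Fiorini, G.~Joret, S.~Weltge, and Y.~Yuditsky.
Integer programs with bounded subdeterminants and two nonzeros per row.
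{\em Journal of the ACM}, 72, 2025. arXiv:2106.05947.

\bibitem{GM16}
D.~V. Gribanov and D.~S. Malyshev.
The complexity of some graph problems with bounded minors of their constraint matrices.
{\em Zhurnal Srednevolzhskogo Matematicheskogo Obshchestva}, 18(3):19--31, 2016.

\bibitem{GMPV}
D.~V. Gribanov, D.~S. Malyshev, P.~M. Pardalos, and S.~I. Veselov.
FPT-algorithms for some problems related to integer programming.
{\em Journal of Combinatorial Optimization}, 35:1128--1146, 2018. arXiv:1712.06309.

\bibitem{KW}
S.~Kuhlmann and R.~Weismantel.
A threshold phenomenon for the shortest lattice vector problem in the infinity norm.
Preprint, 2025.

\bibitem{Len83}
H.~W. Lenstra, Jr.
Integer programming with a fixed number of variables.
{\em Mathematics of Operations Research}, 8:538--548, 1983.

\bibitem{NNSZ}
M.~N\"agele, C.~N\"obel, R.~Santiago, and R.~Zenklusen.
Advances on strictly $\Delta$-modular IPs.
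In {\em Proceedings of IPCO}, 2023.

\bibitem{NSZ22}
M.~N\"agele, R.~Santiago, and R.~Zenklusen.
Congruency-constrained TU problems beyond the bimodular case.
In {\em Proceedings of SODA}, pages 2743--2790, 2022.

\bibitem{OH01}
H.~Ohsugi and T.~Hibi.
Convex polytopes all of whose reverse lexicographic initial ideals are squarefree.
{\em Proceedings of the American Mathematical Society}, 129:2541--2546, 2001.

\bibitem{PSWX}
J.~Paat, I.~Stallknecht, Z.~Walsh, and L.~Xu.
On the column number and forbidden submatrices for $\Delta$-modular matrices.
{\em SIAM Journal on Discrete Mathematics}, 38:1--18, 2024. arXiv:2212.03819.

\bibitem{Pap81}
C.~H. Papadimitriou.
On the complexity of integer programming.
{\em Journal of the ACM}, 28:765--768, 1981.

\bibitem{Sch86}
A.~Schrijver.
{\em Theory of Linear and Integer Programming}.
Wiley, 1986.

\bibitem{She97}
V.~N. Shevchenko.
{\em Qualitative Topics in Integer Linear Programming}.
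Translations of Mathematical Monographs 156, American Mathematical Society, 1997.

\bibitem{Sul06}
S.~Sullivant.
Compressed polytopes and statistical disclosure limitation.
{\em Tohoku Mathematical Journal}, 58:433--445, 2006.

\bibitem{Ves08}
S.~I. Veselov.
Bounds for solution of linear diophantine equations.
arXiv:0806.4966, 2008.

\bibitem{VC09}
S.~I. Veselov and A.~J. Chirkov.
Integer program with bimodular matrix.
{\em Discrete Optimization}, 6:220--222, 2009.

\end{thebibliography}

\end{document}
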